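\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}{\z@}{1ex \@plus 1ex}{-1em}{\normalfont\bfseries}}
\makeatother

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\SU}{\mathcal{SU}_C}
\newcommand{\BP}{\mathsf{BP}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\two}{\langle 2\rangle}
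\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\hol}{hol}

\title[Irrationality of moduli of bundles]{Irrationality of moduli of vector and parabolic bundles \\ on all curves of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the rationality problem for moduli spaces of vector bundles and parabolic bundles with fixed determinant on a complex curve $C$. We show that the moduli space of rank 4 bundles with trivial determinant is not stably rational, for every curve $C$ of genus at least 360. More generally, if the rank, the degree and the parabolic multiplicities are divisible by 4, the moduli space has no decomposition of the diagonal once the genus exceeds an explicit bound. The curve is arbitrary and no degeneration is used. The obstruction comes from a power operation in Morava $E$-theory, and we detect it at the fixed points of the Heisenberg group on the space of framed bundles.
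\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g$ and $L$ a line bundle of degree $d$. We write $\SU(r,L)$ for the moduli space of semistable bundles of rank $r$ and determinant $L$, and $\SU(r)$ when $L$ is trivial. A parabolic bundle carries in addition a weighted flag in each of finitely many fibers. The dimensions of the graded pieces of these flags are its multiplicities.

In low genus, several of these moduli spaces have explicit models. In rank 2 one finds a quartic del Pezzo surface for the line with five points \cite{LS}, the surface $\P^1\times\P^1$ for an elliptic curve with two points \cite{FV}, and $\SU(2)\cong\P^3$ in genus 2 \cite{NR}. All these models are rational. In general the moduli spaces with fixed determinant are unirational, and their rationality is a classical problem (see \cite{Newstead} and \cite{BY}).

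Suppose that $g\geq 2$ and let $h=\gcd(r,d)$. King and Schofield \cite{KS} proved that $\SU(r,L)$ is birational to the product of $\SU(h)$ with an affine space. It is therefore rational when $h=1$. Hoffmann \cite{Hoffmann} extended this to parabolic bundles, where $h$ is the greatest common divisor of the rank, the degree and the multiplicities. For $h>1$, the Brauer group of a smooth projective model gives no obstruction \cite{BHH}. The specialization method of \cite{Voisin} and \cite{CTP} is designed for the very general member of a family. Here we are interested in a result that holds for every curve.

We say that a smooth projective variety $M$ has a \emph{2-local decomposition of the diagonal} if
\begin{equation}\label{eq:diag}
N\Delta_M=N\,(M\times\{\mathrm{pt}\})+Z
\end{equation}
in the Chow group of $M\times M$, where $N$ is odd and no component of $Z$ dominates the first factor. This property is a stable birational invariant. It holds with $N=1$ when $M$ is stably rational, or only retract rational \cite{CTP}. Our main result is the following:

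\begin{thmx}\label{th:main}
Let $2^s$ be the largest power of $2$ dividing $\gcd(r,d)$, and assume $s\geq 2$. Let $C$ be any smooth projective complex curve of genus
\[ g\geq 4(s^2+2)(4^s-1). \]
Then no smooth projective model of $\SU(r,L)$ has a 2-local decomposition of the diagonal. Hence $\SU(r,L)$ is neither stably rational nor retract rational. In particular, this applies to $\SU(4)$ for every curve of genus $g\geq 360$.
\end{thmx}

The parabolic version does not depend on the weights or on the position of the points:

\begin{thmx}\label{th:par}
Theorem \ref{th:main} also holds for the moduli spaces of stable parabolic bundles with fixed determinant, where $2^s\geq4$ is the largest power of $2$ dividing the rank, the degree and all the multiplicities.
\end{thmx}

We have not tried to optimize the bound on $g$, and we do not treat the case where $4$ does not divide $h$.

The obstruction is expressed in the Morava $E$-theory $\E$ of height $m\geq 2$ at the prime 2. Put $q=2^m$, and let $a\in\E_0$ be the coefficient of $t^{q/2}$ in the 2-series of the formal group. This element is not a unit. We call a class in $\E^0(M)\otimes\Q$ \emph{numerically integral} if it takes integral values on all complex bordism classes of $M$.

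\begin{thmx}\label{th:div}
Assume that $M$ has a 2-local decomposition of the diagonal, and let $\bar\alpha\in H^{2q-2}(M,\Q_2)$. If $a\bar\alpha$ is the leading term of a numerically integral class, then so is $\bar\alpha$.
\end{thmx}

In Section \ref{sec:power} we prove this with a bound on the denominators of the new class. To apply it to $\SU(n)$ with $n=2^s$, we use the Heisenberg subgroup $A\subset\mathrm{PGL}_n$. Its fixed points on the space of framed bundles are the $n$-torsion points $\eta$ of the Jacobian. When $n\geq4$, the line bundle $\eta^{n/2}$ extends to a locally constant function on the fixed locus of every index 2 subgroup of $A$. This is true on every curve, and it produces a numerically integral class on the moduli space (Section \ref{sec:class}). We test this class by an alternating sum over the fixed points, taken along $2k$ loops of the curve. The test gains $3k$ units of valuation, whereas the division by $a$ loses about $2k$. For large $k$ this is a contradiction (Section \ref{sec:final}).

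\paragraph{Related ideas}
Benoist and Ottem \cite{BO} used the instability of Steenrod operations to show that a cohomology class does not come from a divisor. Vishik \cite{Vishik} used unstable operations to divide cobordism classes of low codimension by generators of the Lazard ring. Theorem \ref{th:div} combines these two ideas, and rests on the congruence for power operations studied by Rezk \cite{Rezk}. The invariant $\eta^{n/2}$ is modelled on Platonov's examples of division algebras with nontrivial $SK_1$ \cite{Platonov}. Lemma \ref{lem:root} is an elementary substitute for Poincar\'e duality for orbifolds in Morava $K$-theory \cite{Cheng}, \cite{AB}.

\section{Framed bundles and models of the moduli space}\label{sec:framed}

In this Section we collect the geometric input. We fix $s\geq2$ and set
\[ n=2^s,\qquad m=2s,\qquad q=2^m=n^2,\qquad k=(2s^2+4)(q-1). \]
The hypothesis on the genus reads $g\geq 2k$. Let $V=\C^n$ and $G=\mathrm{PGL}(V)$. Let $A\cong(\Z/2)^m$ be the image of the Heisenberg group in $K=\mathrm{PU}(n)\subset G$. It acts irreducibly on $V$, and $\End V$ is its regular representation.

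\subsection{Abelian subgroups}
Let $B\subset G$ be a finite abelian subgroup. The commutator of lifts is an alternating pairing on $B$. The irreducible summands of $V$ all have the same dimension, which is the square root of the index of the radical. We say that $B$ is \emph{large} if it contains an index 2 subgroup $H$ of a conjugate of $A$. Under $H$, the space $V$ is the sum of two non-isomorphic irreducible subspaces $V_+$ and $V_-$ of dimension $n/2$.

\begin{lemma}\label{lem:ab}
Let $B\subset G$ be a finite abelian subgroup.
\begin{enumerate}
\item If $B$ is reducible, it preserves a subspace of dimension $n/2$.
\item If $B$ is large, every irreducible subgroup of $B$ is conjugate to $A$.
\item If $B\cong(\Z/2)^j$ with $j\geq m-1$, and $\End V$ is a multiple of the regular representation, then $B$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
The common dimension of the summands divides $n$, which gives (1). In (2), the group $B$ is itself irreducible. Its pairing is then nondegenerate, so it has order $q$ and even rank. The rank is at least $m-1$, so $B$ is elementary abelian, and hence conjugate to $A$. The given subgroup also has order $q$, so it equals $B$.

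In (3), the lifts of nontrivial elements have trace zero. If the radical has rank $j_0$, then $V$ contains with equal multiplicity all the $2^{j_0}$ irreducible projective representations with the given cocycle. Each has dimension $2^{(j-j_0)/2}$, so $j+j_0\leq m$. Thus $(j,j_0)$ is $(m,0)$ or $(m-1,1)$, and the multiplicity is one. The pairing now determines $B$ up to conjugacy, and we find $A$ or an index 2 subgroup of $A$.
\end{proof}

\subsection{Framed bundles and their labels}
Fix a point $o\in C$. Let $X$ be the moduli space of semistable rank $n$ bundles $E$ with trivial determinant, together with an isomorphism $E_o\cong V$. It is a smooth quasi-projective $G$-variety with good quotient $\SU(n)$ \cite[Theorem 4.10]{Simpson}. If a subgroup of $G$ fixes a point of $X$, its preimage in $\mathrm{GL}(V)$ acts on $E$. In particular, $X^A$ consists of the bundles $V\otimes\eta$ with $\eta\in J[n]$, where $J$ is the Jacobian.

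A point fixed by $H$ is of the form $E=(V_+\otimes\eta_+)\oplus(V_-\otimes\eta_-)$, with $(\eta_+\otimes\eta_-)^{n/2}$ trivial. We define its \emph{label} as
\[ (\eta_+\otimes\eta_-)^{n/4}\in J[2]. \]
This is where we need $n\geq4$. The label is locally constant on $X^H$. For a point fixed by a large group $B$, it does not depend on the choice of $H\subset B$. Indeed, if $B$ is reducible, then $V_\pm$ are its irreducible summands. Otherwise $E=V\otimes\eta$, and the label is $\eta^{n/2}$.

Choose standard generators $\mathsf a_i,\mathsf b_i$ of $\pi_1(C,o)$, and let $\hol:J\to(S^1)^{2k}$ be the unitary holonomy along $\mathsf a_1,\dots,\mathsf a_{2k}$. We set $\omega=1$ at the points whose label lies in the kernel of $\hol$, and $\omega=0$ at the other labelled points.

\subsection{Birational models}\label{sub:models}
Since $X$ is affine over its projective quotient, it is the semistable locus of a smooth projective $G$-variety $\overline X$. Kirwan's partial desingularization \cite{Kirwan} is an equivariant blow-up $\overline X_1\to\overline X$ whose semistable locus $X_1$ is smooth, maps to $X$, and consists of stable points. Thus $[X_1/G]$ is a smooth proper Deligne--Mumford stack, and its generic stabilizer is trivial.

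\paragraph{The variety $M$ and the stack $\mM$}
Choose a smooth projective variety $M$ with a birational morphism to $X_1/G$, such that the complement of a simple normal crossing divisor $\bigcup D_i$ is an open substack of $[X_1/G]$. By Abhyankar's lemma, applied in local finite quotient charts, we obtain morphisms
\[ M\xleftarrow{\ \pi\ }\mM\longrightarrow[X_1/G]\longrightarrow[X/G]. \]
Here $\mM$ is the root stack whose order along $D_i$ is the order of the local monodromy. We discard the $D_i$ of order one, and write $\mD_i\subset\mM$ for the reduced preimages of the others. The generic stabilizer of each $\mD_i$ has nontrivial image in $G$.

The stabilizer of a point $p$ of $\mM$ maps onto a finite abelian subgroup $B_p\subset G$, defined up to conjugacy. Let
\[ \Sigma_0\subset\Sigma\subset\mM \]
be the closed substacks where $B_p$ is conjugate to $A$, respectively large. The function $\omega$ is defined and locally constant on $\Sigma$.

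\paragraph{The variety $X'$}
Choose an equivariant projective birational morphism $b:X'\to X$ such that $X'$ is smooth, maps to $\overline X_1$, and the quotient map is a morphism $f:X'\to M$. We may assume that $f^{-1}(\bigcup D_i)$ has simple normal crossings. Let $X'_1$ be the preimage of $X_1$. The stabilizer of an unstable point lies in a proper parabolic subgroup \cite{Kempf}. As $A$ is irreducible, $X'_1$ contains all the fixed points of $A$ in $X'$.

\section{Cohomology theories and root stacks}\label{sec:coh}

\subsection{Three cohomology theories}
We work at the prime 2, with the following complex oriented theories:
\begin{itemize}
\item The completed Brown--Peterson theory $\BP$, with $\BP_*=\Z_2[v_1,v_2,\dots]$ on the Araki generators.
\item The completed Johnson--Wilson theory $\R$ of height $l$. The ring $\R_*$ is the graded completion of $\Z_2[v_1,\dots,v_{l-1},v_l^{\pm1}]$ at $(2,v_1,\dots,v_{l-1})$. The integer $l\geq m$ will be chosen very large.
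\item The Morava $E$-theory $\E$ of height $m$, with $\E_0=\Z_2[[u_1,\dots,u_{m-1}]]$. We identify all its even degrees with degree 0. The map $\BP\to\E$ sends $v_i$ to $u_i$ for $i<m$, to $1$ for $i=m$, and to $0$ for $i>m$.
\end{itemize}
On finite complexes, the last two are obtained from $\BP$ by extension of scalars \cite{Landweber}. We write $F$ for the formal group law and $[2](t)=t\two(t)$ for its 2-series. For a finite abelian group $B$, the ring $\R^*(\mathrm BB)$ is finite and free over $\R_*$ and classifies the homomorphisms $B^\vee\to F$. The same holds for $\E$ \cite{HKR}. We denote by $x_\chi$ the first Chern class of a character $\chi$.

A \emph{rational class} is an element of a cohomology group tensored with $\Q$. It is \emph{integral} if it comes from the group itself. Define $\lambda_j\in\BP_*\otimes\Q$ by
\[ \frac{1}{2^{s^2}\two(t)}=\sum_{j\geq0}\lambda_jt^j. \]
We say that a rational class is \emph{moderate} if it has the form $\sum_{j<k}\lambda_jy_j$ with $y_j$ integral.

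\subsection{Deligne--Mumford stacks}
The cohomology of a stack is that of its classifying space. Our Deligne--Mumford stacks are built from finitely many cells times classifying spaces of finite groups. We say that a class vanishes at a point if it vanishes on the classifying space of the stabilizer. Induction on cells gives the following facts, for integral and for rational classes:
\begin{itemize}
\item A class that vanishes at every point outside a closed substack $\mathcal Z\subset\mW$ acts nilpotently on $\R^*(\mW,\mathcal Z)$. In particular, an idempotent is determined by its values at the points.
\item A class that is invertible at every point is invertible.
\end{itemize}

\begin{lemma}\label{lem:root}
Let $\mW$ be a smooth variety or its quotient stack by a finite group. Let $\pi:\mW'\to\mW$ be a root stack along the components of a simple normal crossing divisor, with reduced preimages $\mD_i$. There is an $\R^*(\mW)$-linear retraction
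\[ \Pi:\R^*(\mW')\to\R^*(\mW) \]
of $\pi^*$, compatible with restriction to open substacks, such that $\mathrm{id}-\pi^*\Pi$ factors $\R_*$-linearly through the restriction to $\bigsqcup\mD_i$.
\end{lemma}

\begin{proof}
Consider first the root of order $r$ along one smooth divisor $D$ of a smooth Deligne--Mumford stack. Let $\iota:\mD\to\mW'$ be the inclusion, and let $\nu$ and $x$ be the Chern classes of the normal bundles of $D$ and $\mD$. The gerbe $\mD$ is homotopy equivalent to a circle bundle over $D\times\C\P^\infty$, so
\[ \R^*(\mD)=\R^*(D)[[x]]/([r](x)-\nu). \]
By Weierstrass preparation, this is free over $\R^*(D)$ on $1,x,\dots,x^{N-1}$ for some $N$. Let $Q$ be the span of $x,\dots,x^{N-1}$.

The stack $\mW$ is the homotopy pushout of $D\leftarrow\mD\to\mW'$. This gives a long exact sequence with terms $\R^*(\mW)\to\R^*(\mW')\to Q$. The second map has the section $x^iy\mapsto\iota_*(x^{i-1}y)$. Hence $\R^*(\mW')=\R^*(\mW)\oplus Q$, and we take $\Pi$ to be the first projection. It commutes with restriction to open substacks and to transversal divisors. The general case follows by extracting one root at a time.
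\end{proof}

\subsection{The idempotent of $A$}\label{sub:idem}
A closed $K$-manifold $T$ defines a class $[T]\in\R^0(\mathrm BG)$, the Becker--Gottlieb transfer of $1$. The product $[T]y$ is the transfer of the pullback of $y$. The map $T\mapsto[T]$ factors through the Burnside ring of $K$, in which $T$ is determined by the Euler characteristics of its fixed loci \cite{tomDieck}.

For $T=K/A$, the fixed locus of $A$ is a finite set. Its cardinality $w$ divides $|\mathrm{Sp}_{m}(\mathbb F_2)|$, whose 2-part is $2^{s^2}$. A proper subgroup of $A$ commutes with a circle, which acts on its fixed locus with finite stabilizers, so the Euler characteristic is zero. Therefore
\[ \eps=[K/A]/w \]
is a rational idempotent, and $2^{s^2}\eps$ is integral. It vanishes on the finite abelian subgroups that are not conjugate to $A$. Writing $\eps y=\eps\cdot\eps y$, we also see that
\begin{equation}\label{eq:detect}
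(\eps y)|_{\mathrm BA}=0\implies\eps y=0\qquad\text{for }y\in\R^*(\mathrm BG).
\end{equation}

Let $e\in\BP^{2q-2}(\mathrm BG)$ be the top Chern class of $\mathfrak{sl}(V)$. On $\mathrm BA$ it is the product of the $x_\chi$ over the nontrivial characters. It vanishes on every proper subgroup of $A$, so $\eps e=e$ on $\mathrm BA$. For $\chi$ nontrivial, $\two(x_\chi)$ is the transfer of $1$ from $\ker\chi$. Hence $\eps\two(x_\chi)=0$, and $x_\chi$ is invertible in $\eps\R^*(\mathrm BA)\otimes\Q$.

\section{The power operation and the division theorem}\label{sec:power}

This Section is independent of the moduli problem. Let $Y$ be a smooth projective variety. We filter $\E^0(Y)\otimes\Q$ by skeleta, so that $\Phi^j/\Phi^{j+1}=H^{2j}(Y,\E_0[1/2])$. The \emph{leading term} of a class in $\Phi^j$ is its image in this quotient. Pullbacks and Gysin maps induce the ordinary ones on leading terms.

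\begin{lemma}\label{lem:num}
A rational class $y$ on $Y$ is numerically integral if, and only if, $\mu y$ is integral for some $\mu\in\E_0\setminus2\E_0$. Hence numerically integral classes are stable under products, pullbacks and Gysin maps.
\end{lemma}

\begin{proof}
The module $\E_*(Y)$ is generated by complex bordism classes. If $\mu y$ is integral, the values of $y$ lie in $\E_0[1/2]\cap\mu^{-1}\E_0=\E_0$. The converse is the universal coefficient theorem over the discrete valuation ring $(\E_0)_{(2)}$.
\end{proof}

\subsection{The operation}
We recall the properties of the square power operation in $\E$ (see \cite{AHS} and \cite{Rezk}). It is a natural multiplicative map
\[ P:\E^0(Y)\to\E^0(Y)\otimes_{\E_0}\E_0[[z]]/[2](z). \]
At $z=0$ it is the square. Its reduction to $\D=\E_0[[z]]/\two(z)$ is a ring homomorphism $\psi$. On $\C\P^\infty$, this homomorphism defines an isogeny $F\to\psi_*F$ over $\D$ with kernel $\{0,z\}$. The derivative $\kappa$ of the isogeny is $z$ times a unit. On $\Phi^j/\Phi^{j+1}$, the map $\psi$ acts on the coefficients and multiplies by $\kappa^j$.

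The ring $\D$ is regular local, and free of rank $q-1$ over $\E_0$. For a rational class $y$, we set
\[ \mathsf T(y)=\tfrac12\bigl(y^2+\Tr_{\D/\E_0}\psi(y)\bigr). \]

\begin{lemma}\label{lem:T}
The operation $\mathsf T$ preserves numerically integral classes.
\end{lemma}

\begin{proof}
Modulo 2, the series $[2](z)$ is a series in $z^2$. The trace of the algebra $\E_0[[z]]/[2](z)$ therefore takes values in $2\E_0$.

Isogenous formal groups have the same height, so the closed point is the only point of $\operatorname{Spec}\D$ that $\psi$ sends to the closed point. Hence $\psi:\E_0\to\D$ is finite, and every height one prime of $\D$ containing 2 contracts to $(2)$. It follows that, for $\mu\notin2\E_0$, the element $P(\mu)$ becomes invertible after localizing $\E_0$ at $(2)$.

If $\mu y$ is integral, then $2\mathsf T(y)$ is the trace of $P(\mu y)P(\mu)^{-1}$. Thus $\mathsf T(y)$ is integral after localization at $(2)$, and Lemma \ref{lem:num} applies.
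\end{proof}

\subsection{Valuations}\label{sub:val}
Normalize the valuation of $\overline\Q_2$ by $\val(2)=q-1$, and specialize all the $u_i$ to zero. The Weierstrass polynomial of $\two(t)$ becomes an Eisenstein polynomial of degree $q-1$. The nonzero 2-torsion points of $F$ thus have valuation 1. Sending $z$ to any of them, we define $\val$ on $\E_0[1/2]$ and on $\D[1/2]$.

\begin{lemma}\label{lem:val}
The element $\gamma=\frac12\Tr(\psi(a)\kappa^{q-2})$ is a unit of $\E_0$. Moreover,
\[ \val\lambda_j\geq-(s^2+1)(q-1)-j,\qquad\val\psi(\lambda_j)\geq-(s^2+1)(q-1)-2j. \]
\end{lemma}

\begin{proof}
The isogeny is $t(t-z)$ times a unit. The 2-torsion points of $\psi_*F$ are the images of the solutions of $[2](t)\in\{0,z\}$. The solutions of $[2](t)=0$ give $q/2-1$ nonzero points, of valuation 2. The solutions of $[2](t)=z$ have valuation $1/q$ and give $q/2$ points of valuation $2/q$. The Newton polygon of the 2-series of $\psi_*F$ therefore has a vertex at $(q/2,1)$, so $\val\psi(a)=1$.

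Since $z$ divides $\kappa$, the trace computation of Lemma \ref{lem:T} shows that $\gamma\in\E_0$. After specialization, $\psi(a)\kappa^{q-2}$ is twice a unit in a totally ramified extension of $\Z_2$ of odd degree. The trace of such a unit is odd, so $\gamma$ is a unit.

Finally, $\two(t)$ is a unit times $\prod(t-\zeta)$, where $\zeta$ runs over the nonzero 2-torsion points. Expanding the inverse of each factor, for $F$ and for $\psi_*F$, gives the two inequalities.
\end{proof}

\subsection{Division by $a$}
We now prove Theorem \ref{th:div} in a more precise form.

\begin{theorem}\label{th:div2}
Assume that $M$ has a 2-local decomposition of the diagonal. Let $\sigma\in\Phi^{q-1}$ be a numerically integral class with leading term $a\bar\alpha$, where $\bar\alpha\in H^{2q-2}(M,\Q_2)$. Write $\sigma=\sum\mu_jy_j$ with $\mu_j\in\E_0[1/2]$ and $y_j$ integral. Then there is a numerically integral class $\beta\in\Phi^{q-1}$ with leading term $\bar\alpha$, which is a linear combination of integral classes with coefficients
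\[ \tfrac12\mu_i\mu_j\qquad\text{and}\qquad\tfrac12\Tr\bigl(z^i\psi(\mu_j)\bigr). \]
\end{theorem}

\begin{proof}
Let $Z_\nu$ be resolutions of the components of the cycle $Z$ in \eqref{eq:diag}, and $n_\nu$ their multiplicities. We can arrange that the first projection factors as
\[ Z_\nu\xrightarrow{\ p_\nu\ }Y_\nu\xrightarrow{\ \iota_\nu\ }M, \]
with $Y_\nu$ smooth and projective of dimension $\dim M-1$. For this, resolve the image and multiply it by a projective space if needed. Let $r_\nu:Z_\nu\to M$ be the second projection. By \eqref{eq:diag}, the operator $\sum n_\nu\iota_{\nu*}p_{\nu*}r_\nu^*$ is multiplication by $N$ on ordinary cohomology of positive degree.

The class $\sigma_\nu=p_{\nu*}r_\nu^*\sigma$ lies in $\Phi^{q-2}$, with leading term $a\cdot p_{\nu*}r_\nu^*\bar\alpha$. Its square lies in $\Phi^{q-1}$. Thus $\mathsf T(\sigma_\nu)$ has leading term $\gamma\cdot p_{\nu*}r_\nu^*\bar\alpha$. We set
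\[ \beta=(N\gamma)^{-1}\sum n_\nu\,\iota_{\nu*}\mathsf T(\sigma_\nu). \]
This class has leading term $\bar\alpha$, and it is numerically integral by Lemmas \ref{lem:num}, \ref{lem:T} and \ref{lem:val}. The list of coefficients is obtained by expanding $\mathsf T\bigl(\sum\mu_j\,p_{\nu*}r_\nu^*y_j\bigr)$.
\end{proof}

\begin{remark}
If we applied $\mathsf T$ on $M$ itself, the factor $\gamma$ would be replaced by $\frac12\Tr(\psi(a)\kappa^{q-1})$, which is not a unit. The decomposition of the diagonal serves only to lower the degree by one.
\end{remark}

\section{Restriction to the torsion points}\label{sec:test}

In this Section we define the map that will detect our obstruction. From now on, $M$ is the model of $\SU(n)$ chosen in Section \ref{sub:models}. There is a continuous $A$-equivariant map
\[ \mathrm{SU}(n)^{2k}\to X, \]
which sends $(g_1,\dots,g_{2k})$ to the flat bundle with monodromy $g_i$ along $\mathsf a_i$ and trivial monodromy along the other generators. For $\mathbf j\in\{0,1\}^{2k}$, let $\eta_{\mathbf j}\in X^A$ be the image of the tuple of scalars $\exp(2\pi\sqrt{-1}\,j_i/n)$. Its label has holonomy $(-1)^{j_i}$ along $\mathsf a_i$. Hence $\omega(\eta_{\mathbf j})=1$ only for $\mathbf j=\mathbf0$.

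In each of our three theories, we define maps to the cohomology of $\mathrm BA$ by
\[ \nabla(y)=\sum_{\mathbf j}(-1)^{|\mathbf j|}\,y|_{\eta_{\mathbf j}}\quad\text{for $y$ on $[X/A]$},\qquad\delta(y)=\nabla(b_*f^*y)\quad\text{for $y$ on $M$}. \]
We write $\Fil^j$ for the classes on $\mathrm BA$ that vanish on the $(j-1)$-skeleton.

\begin{lemma}\label{lem:conn}
The map $\nabla$ takes values in $\Fil^{6k}$.
\end{lemma}

\begin{proof}
Pull $y$ back to $\mathrm{SU}(n)^{2k}$, and let $p_i$ be the map replacing $g_i$ by $1$. The class $\prod(1-p_i^*)y$ comes from the equivariant cohomology of the pair $(\mathrm{SU}(n)^{2k},T)$, where $T$ is the set on which some $g_i$ equals $1$. Its restriction to the fixed point with $\mathbf j=(1,\dots,1)$ is $\nabla(y)$. Since $\mathrm{SU}(n)$ is 2-connected, the pair is $(6k-1)$-connected, and so is the pair of Borel constructions. The $(6k-1)$-skeleton of $\mathrm BA$ can therefore be pushed into the Borel construction of $T$.
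\end{proof}

After the specialization of Section \ref{sub:val}, choose an isomorphism between $A^\vee$ and the group of 2-torsion points of $F$. This gives a homomorphism $\E^0(\mathrm BA)\to\overline\Z_2$, and hence a function $\val$ on $\E^0(\mathrm BA)\otimes\Q$. We have $\val x_\chi=1$ for $\chi$ nontrivial, and $\val e=q-1$.

\begin{lemma}\label{lem:skel}
If $y\in\Fil^{2j}\E^0(\mathrm BA)$, then $\val y\geq j$. In particular, $\val\delta(y)\geq3k$ for every integral class $y$ on $M$.
\end{lemma}

\begin{proof}
Let $I$ be the ideal generated by the $x_\chi$. The Atiyah--Hirzebruch spectral sequence consists of finitely generated modules over the polynomial ring on these classes. So there is a constant $c$ with $\Fil^{2j}\subset I^{j-c}+\Fil^N$ for all $j\geq c$ and all $N$. By compactness of $\E^0(\mathrm BA)$, we get $\Fil^{2j}\subset I^{j-c}$. Applied to $y^N$, this gives $N\val y\geq Nj-c$ for large $N$. The second assertion follows from Lemma \ref{lem:conn}.
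\end{proof}

\begin{lemma}\label{lem:alg}
If $y\in\Phi^j$ is a numerically integral class on $M$, then $\val\delta(y)\geq j$.
\end{lemma}

\begin{proof}
Let $A$ act by signs on $U=(\C^N\setminus0)^m$. The map $U/A\to\mathrm BA$ is $(2N-1)$-connected. Consider the algebraic cobordism class of the projective morphism
\[ (b,f):X'\times_AU\to(X\times_AU)\times M. \]
Let $\Gamma$ be the alternating sum of its restrictions to the $\{\eta_{\mathbf j}\}\times U/A\times M$. The restriction of $\delta$ to $U/A$ is the action of the correspondence $\Gamma$.

The variety $U/A$ is open in a vector bundle over $(\P^{N-1})^m$. By localization, homotopy invariance and the projective bundle formula in algebraic cobordism \cite{LM}, we can write $\Gamma=\sum x^{\mathbf i}Z_{\mathbf i}$. Here $x^{\mathbf i}$ is a monomial in the $x_\chi$, and $Z_{\mathbf i}$ is a bordism class of $M$ of complex dimension $|\mathbf i|$. If $2^Ly$ is integral, it follows that
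\[ \delta(y)-\sum x^{\mathbf i}\langle y,Z_{\mathbf i}\rangle\in2^{-L}\Fil^{2N}. \]
The pairings $\langle y,Z_{\mathbf i}\rangle$ are integral, and they vanish for $|\mathbf i|<j$. We conclude by Lemma \ref{lem:skel}, taking $N$ large.
\end{proof}

\section{A numerically integral class on the moduli space}\label{sec:class}

The goal of this Section is the following result:

\begin{theorem}\label{th:class}
There exist a numerically integral class $\alpha\in\E^0(M)\otimes\Q$ and an integral class $c_0\in\Phi^1$ such that:
\begin{enumerate}
\item The class $\alpha$ lies in $\Phi^{q-1}$, and its leading term belongs to $H^{2q-2}(M,\Q_2)$.
\item The class $(a-c_0)\alpha$ is moderate.
\item We have $\val\delta(\alpha)=q-1$.
\end{enumerate}
\end{theorem}

We first construct a class on the stack $\mM$, and then move it to $M$ with Lemma \ref{lem:root}. The retraction $\Pi$ introduces negative powers of $v_l$, which would spoil (1). For this reason we work in the theory $\R$ of large height, and discard these powers at the end.

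\subsection{The class on the stack}
The idempotent $\eps$ vanishes at the points of $\mM$ outside $\Sigma_0$. Hence restriction to $\Sigma_0$ is an isomorphism on the $\eps$-part of rational cohomology. In this part there is thus a unique idempotent $\eps_\omega$ that restricts to $\omega\eps$ on $\Sigma_0$. We define
\[ \theta=\eps_\omega\,e\in\R^{2q-2}(\mM)\otimes\Q. \]

Let $\mathcal A$ be the image of $\R^*(\mathrm BA)$ in $\eps\R^*(\mathrm BA)\otimes\Q$, and consider the Chern polynomial
\[ Q(t)=\sum_i(-1)^ic_i(\End V)\,t^{q-i}. \]
Over $\mathcal A$ it equals $\prod_{\chi}(t-x_\chi)$. The $x_\chi$ are roots of $[2](t)$, and their differences are not zero divisors by Section \ref{sub:idem}. Therefore $Q(t)$ divides $[2](t)$ over $\mathcal A$.

\begin{lemma}\label{lem:c}
There is a class $c\in\R^*(\mathrm BG)$, vanishing at the base point, such that $(a-c)\theta=0$.
\end{lemma}

\begin{proof}
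Divide $[2](t)$ by $Q(t)$ over $\R^*(\mathrm BG)$, and write $a-c$ for the coefficient of $t^{q/2}$ in the remainder. At the base point $Q(t)=t^q$, so $c$ vanishes there. Over $\mathcal A$ the remainder is zero, so $(a-c)\eps=0$ by \eqref{eq:detect}.
\end{proof}

The next Proposition uses that $\omega$ is locally constant on $\Sigma$, and not only on $\Sigma_0$.

\begin{proposition}\label{prop:int}
There is a homogeneous element $\mu\in\R_*\setminus2\R_*$ such that $\mu\theta$ is integral.
\end{proposition}

\begin{proof}
Let $B\subset G$ be a finite abelian subgroup which is not large. Evaluating on the Chern classes of $\End V$, we map $\R_*[c_1,\dots,c_q]$ to $\mathcal A$ and to $\R^*(\mathrm BB)$. Let $\mathfrak p_A$ and $\mathfrak p_B$ be the kernels. We claim that $\mathfrak p_A+\mathfrak p_B$ contains an element of $\R_*\setminus2\R_*$.

Suppose not. Both rings are finite over $\R_*$. By Nakayama's lemma and lying over, they have points with values in an algebraic closure of the fraction field of $\R_*/2$ that give the same polynomial $Q$. These points are homomorphisms $\varphi_A$ and $\varphi_B$ from $A^\vee$ and $B^\vee$ to the torsion points of $F$. Since $v_1\neq0$ in this field, $0$ is a root of multiplicity two of the Weierstrass polynomial of $[2](t)$. As $Q$ divides that polynomial, the kernel of $\varphi_A$ has order at most 2. Its image is a group $\Gamma\cong(\Z/2)^j$ with $j\geq m-1$. The weights of $B$ on $\End V$ generate $B^\vee$, and $\varphi_B$ distributes them evenly over $\Gamma$. So the subgroup $\Gamma^\vee\subset B$ is large by Lemma \ref{lem:ab}(3). This contradiction proves the claim.

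Only finitely many conjugacy classes of groups $B_p$ occur. Taking a product over those which are not large, we find homogeneous elements $y\in\R^*(\mathrm BG)$ and $\mu\in\R_*\setminus2\R_*$ such that $y$ vanishes at every point of $\mM\setminus\Sigma$, and $y=\mu$ in $\mathcal A$. By \eqref{eq:detect}, we have $\eps y=\mu\eps$. After replacing $y$ and $\mu$ by powers, $y$ restricts to zero on $\mM\setminus\Sigma$. It then lifts to cohomology with support in $\Sigma$. Write $y=y_0+y_1$, where $y_i$ is supported on the part of $\Sigma$ on which $\omega=i$. Restricting to $\Sigma_0$ shows that $\eps y_1=\mu\eps_\omega$.

It remains to prove that $(1-\eps)e$ is rationally zero on $\Sigma$. Indeed, this gives $(1-\eps)ey_1=0$, and hence $\mu\theta=ey_1$. Let $T$ be the Grassmannian of subspaces of dimension $n/2$ in $V$. The stabilizer in $K$ of a point of $T$ fixes a nonzero vector of $\mathfrak{sl}(V)$, so $[T]e=0$. Therefore
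\[ ([T]+\eps)(1-\eps)e=0. \]
Let $p\in\Sigma$. By Lemma \ref{lem:ab}, a subgroup of $B_p$ is either conjugate to $A$ or has fixed points in $T$. In the second case its fixed locus is a union of products of Grassmannians, and has positive Euler characteristic. Thus $[T]+\eps$ is a unit in the rational Burnside ring of $B_p$. It is therefore invertible on $\Sigma$, which concludes the proof.
\end{proof}

\begin{proposition}\label{prop:bdry}
The restriction of $\theta$ to each divisor $\mD_i$ is moderate.
\end{proposition}

\begin{proof}
We may assume that $\mD_i$ meets $\Sigma_0$, since otherwise $\eps$ vanishes on it. The image of the generic stabilizer is then generated by a nontrivial element $\varsigma$ of a conjugate of $A$. The map $\mD_i\to[X/G]$ factors through $[X^\varsigma/G_\varsigma]$, where $G_\varsigma$ is the centralizer.

A lift of $\varsigma$ has two eigenspaces of dimension $n/2$. The group $G_\varsigma$ permutes them, and this defines a character $G_\varsigma\to\{\pm1\}$. Let $x$ be its Chern class. A bundle in $X^\varsigma$ splits accordingly as $E_1\oplus E_2$, with $\det E_2=(\det E_1)^{-1}$. The map $E\mapsto\hol(\det E_1)$ thus induces a map of topological stacks
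\[ \mD_i\to[(S^1)^{2k}/\pm1]. \]
Identify the tangent space at the origin with $\C^k$, and let $\tau\in\R^{2k}(\mD_i)$ be the pullback of the equivariant Thom class of the origin. On $\Sigma_0\cap\mD_i$, the line bundle $\det E_1$ is the label, so $\tau$ restricts to $\omega x^k$. Consequently
\[ \eps\tau=\eps_\omega x^k\quad\text{on }\mD_i. \]

At the points of $\Sigma_0\cap\mD_i$, our character is nontrivial on the irreducible group $B_p$. Hence the idempotent $\eps\two(x)/2$ vanishes at every point, and is zero. By the definition of the $\lambda_j$, there are series $r_j\in\BP_*[[t]]$ such that
\[ 1-2^{s^2}\two(t)\sum_{j<k}\lambda_jt^j=2^{s^2}t^k\sum_{j<k}\lambda_jr_j(t). \]
We substitute $t=x$ and multiply by $\eps_\omega$. This gives $\eps_\omega=\sum_{j<k}\lambda_j\cdot(2^{s^2}\eps)\,\tau\,r_j(x)$, which is moderate.
\end{proof}

\subsection{Descent to $M$}
Set $\alpha_l=\Pi\theta\in\R^{2q-2}(M)\otimes\Q$. Let $\upsilon\in\BP^0(\mathrm BA)$ be the restriction of $b_*1$ to $\eta_{\mathbf0}$. Its constant term is 1, because $b$ is birational.

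\begin{proposition}\label{prop:desc}
The class $\alpha_l$ takes values in $\R_*$ on $\BP_*(M)$, and $(a-\Pi c)\alpha_l$ is moderate. Moreover, there are classes $\xi_j\in\Fil^{6k}\R^*(\mathrm BA)$ such that
\begin{equation}\label{eq:test}
e\cdot\Bigl(\delta(\alpha_l)-\upsilon e-\sum_{j<k}\lambda_j\xi_j\Bigr)=0.
\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{prop:int}, the values of $\alpha_l$ lie in $\R_*[1/2]\cap\mu^{-1}\R_*=\R_*$. By Lemma \ref{lem:root} and Proposition \ref{prop:bdry}, the class $\theta-\pi^*\alpha_l$ is moderate. We multiply it by $a-c$, use Lemma \ref{lem:c}, and apply $\Pi$. This proves the second assertion.

Let $\mathcal X\to[X'/A]$ be a root stack, of sufficiently divisible order, along the components of $f^{-1}(\bigcup D_i)$. Then $f$ lifts to $\varphi:\mathcal X\to\mM$. Let $\Pi'$ be the retraction given by Lemma \ref{lem:root}, and put $\theta'=\Pi'\varphi^*\theta$. The class $\theta'-f^*\alpha_l$ on $[X'/A]$ is moderate. By Lemma \ref{lem:conn}, it is enough to show that
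\begin{equation}\label{eq:local}
e\cdot(b_*\theta')|_\eta=\omega(\eta)\,e^2\cdot(b_*1)|_\eta\qquad\text{for every }\eta\in X^A.
\end{equation}

Remove from $X$ the points of $X^A$ other than $\eta$, and remove their preimages from $X'$. Over $X'_1$ we have two maps from $\mathcal X$ to $[X_1/G]$, one through $\mM$ and one through $[X'_1/A]$. They agree generically. Since the source is normal and the target is separated, they are isomorphic. Over $X'_1$, the classes $\varphi^*e$ and $\varphi^*\eps$ are thus the pullbacks of $e$ and $\eps$ from $\mathrm BA$. The idempotents $\varphi^*\eps_\omega$ and $\omega(\eta)\eps$ agree there at every point, so they are equal. Hence $\theta'=\omega(\eta)e$ on $[X'_1/A]$.

Now $X'_1$ contains all the fixed points of $A$. So the class $\theta'-\omega(\eta)e$ is killed by $\eps$, and therefore by $e=\eps e$. Pushing forward by $b$ gives \eqref{eq:local}.
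\end{proof}

\subsection{Lowering the height}

\begin{proof}[Proof of Theorem \ref{th:class}]
Choose finitely many homogeneous generators $Z_i$ of $\BP_*(M)$. There are classes $y_i\in\BP^*(M)$ and an integer $L\geq0$ such that every rational class $y$, in $\BP$ or in $\R$, satisfies
\begin{equation}\label{eq:basis}
2^Ly=\sum\langle y,Z_i\rangle\,y_i.
\end{equation}
We may assume that $2^L\lambda_j$ is integral for $j<k$. Let $N=\max(3k,(L+3)(q-1))$, and let $W'\subset W$ be the finite skeleta of $\mathrm BA$ of dimensions $6k-1$ and $2N$. None of these choices depends on $l$.

The $\BP$-cohomology of a finite complex is finitely presented \cite{CS}. Put $\mathsf S=\Z_2[v_1,\dots,v_{l-1}]$. For $l$ large and $T\in\{M,W,W'\}$, there is thus an $\mathsf S$-algebra $\mathsf P(T)$ with
\[ \BP^*(T)=\BP_*\otimes_{\mathsf S}\mathsf P(T),\qquad\R^*(T)=\R_*\otimes_{\mathsf S}\mathsf P(T). \]
We take $l$ so large that the following are also defined over $\mathsf S$: the restriction from $W$ to $W'$, the pairings with the $Z_i$, the elements $a$, $y_i$ and $2^L\lambda_j$ for $j<k$, and the restrictions to $W$ of $x_\chi$, $\upsilon$ and $\delta(y_i)$.

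Let $\rho:\R_*\to\mathsf S$ be the map that keeps the monomials in which $v_l$ has exponent zero. It is $\mathsf S$-linear, so it induces $\mathsf P(T)$-linear maps $\rho:\R^*(T)\to\BP^*(T)$. We set
\[ \alpha=\rho(\alpha_l),\qquad c_0=\rho(\Pi c), \]
and keep the same names for their images in $\E$. Since $\langle\alpha,Z_i\rangle=\rho\langle\alpha_l,Z_i\rangle$, the class $\alpha$ is numerically integral. It comes from $\BP^{2q-2}(M)\otimes\Q$, and $\BP$ is connective with $\BP_0=\Z_2$. This proves (1). The retraction $\Pi$ is the identity outside $\bigcup D_i$, so $c_0$ vanishes at a point and lies in $\Phi^1$.

The coefficients of $\alpha_l$ and $\Pi c$ in \eqref{eq:basis} have degrees bounded independently of $l$. For $l$ large, they contain no positive power of $v_l$. On such elements $\rho$ is multiplicative. Hence $(a-c_0)\alpha=\rho\bigl((a-\Pi c)\alpha_l\bigr)$, and (2) follows from Proposition \ref{prop:desc}.

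Since $\R^*(\mathrm BA)$ has no torsion, equation \eqref{eq:test} holds integrally after multiplication by $2^L$. We restrict it to $W$ and apply $\rho$. By \eqref{eq:basis}, the term $2^L\delta(\alpha_l)$ becomes $2^L\delta(\alpha)$. The class $\xi_j|_W$ is a polynomial in the $x_\chi$ that vanishes on $W'$. Its image under $\rho$ is therefore the restriction of a class $\xi'_j\in\Fil^{6k}\BP^*(\mathrm BA)$. In the theory $\E$, we obtain
\[ 2^Le\cdot\Bigl(\delta(\alpha)-\upsilon e-\sum_{j<k}\lambda_j\xi'_j\Bigr)\in\Fil^{2N}. \]
By Lemma \ref{lem:skel}, the expression in parentheses has valuation at least $2(q-1)$. By Lemmas \ref{lem:val} and \ref{lem:skel},
\[ \val(\lambda_j\xi'_j)>2k-(s^2+1)(q-1)>q-1. \]
As $\val(\upsilon e)=q-1$, this proves (3).
\end{proof}

\section{The irrationality result}\label{sec:final}

\subsection{Rank a power of 2}
We can now compare the two estimates for $\delta$.

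\begin{theorem}\label{th:power}
Let $n=2^s\geq4$ and $g\geq2k$. Then the model $M$ of $\SU(n)$ has no 2-local decomposition of the diagonal.
\end{theorem}

\begin{proof}
Suppose that it has one. With the notation of Theorem \ref{th:class}, the class $\sigma=(a-c_0)\alpha$ is numerically integral and moderate. Its leading term is $a$ times that of $\alpha$. Theorem \ref{th:div2}, applied with $\mu_j=\lambda_j$ for $j<k$, gives a numerically integral class $\beta$ with $\alpha-\beta\in\Phi^q$. By Lemma \ref{lem:alg},
\[ \val\delta(\alpha-\beta)\geq q. \]

On the other hand, $\beta$ is a linear combination of integral classes. By Lemma \ref{lem:val}, the coefficients have valuation at least
\[ -(q-1)-2(s^2+1)(q-1)-2(k-1). \]
Lemma \ref{lem:skel} then yields
\[ \val\delta(\beta)\geq3k-2(k-1)-(2s^2+3)(q-1)=q+1. \]
Thus $\val\delta(\alpha)\geq q$, which contradicts Theorem \ref{th:class}(3).
\end{proof}

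\subsection{Arbitrary rank and parabolic structure}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:par}]
Let $h$ be the greatest common divisor of the rank, the degree and the multiplicities. By \cite{KS} and \cite{Hoffmann}, the moduli space is birational to the product of $\SU(h)$ with an affine space. Write $h=nn'$ with $n=2^s$ and $n'$ odd. Suppose that a smooth projective model $M_h$ of $\SU(h)$ has a 2-local decomposition of the diagonal. Equivalently, over every field extension of $\C$, the zero-cycles of degree zero on $M_h$ have odd order in the Chow group.

Consider the moduli space of rank $h$ bundles with trivial determinant and a subspace of dimension $n$ in the fiber at $o$. Let $Y$ be a smooth projective model of it, with a forgetful morphism $p:Y\to M_h$. The multiplicities are $n$ and $h-n$, so $Y$ is stably birational to $\SU(n)$ by \cite{Hoffmann}.

The generic fiber $T$ of $p$ is birational to a twisted Grassmannian of $n$-planes, attached to a central simple algebra of degree $h$. Over an extension of odd degree, the index of this algebra divides $n$, and $T$ becomes rational. Hence $T$ has a zero-cycle of odd degree $N$. For the same reason, its zero-cycles of degree zero have odd order over every field extension. The closure of the zero-cycle of degree $N$ is a correspondence $\Gamma$ from $M_h$ to $Y$.

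Let $\xi$ be the generic point of $Y$, viewed as a point over $\C(Y)$. The cycle $N\xi-\Gamma_*p(\xi)$ has degree zero and lies on $T_{\C(Y)}$, so it has odd order. By our assumption, $p(\xi)$ differs from a constant point by a cycle of odd order. An odd multiple of $\xi$ is therefore rationally equivalent to a constant cycle. As $Y$ is unirational, this is a 2-local decomposition of its diagonal. This contradicts Theorem \ref{th:power}, and both Theorems follow.
\end{proof}

\end{document}
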